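\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,tcolorbox}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\NC}{\mathsf{NC}^1}
\newcommand{\PL}{{\oplus}\mathsf{L}}
\newcommand{\Path}{\textsc{PathParity}}
\newcommand{\Cover}{\textsc{Cover}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{^{\mathsf T}}

\title{Hardness of Learning Formulas and Neural Networks\\ from Worst-Case Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
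\maketitle

\begin{abstract}
Whether the intractability of learning follows from worst-case complexity assumptions is a question as old as the PAC model. For learners that may draw any polynomial number of examples and output a formula or neural network of any polynomial size, the known lower bounds rest on cryptographic or average-case assumptions.

We prove such lower bounds from two standard worst-case assumptions: the randomized exponential time hypothesis, and the conjecture that determinants over $\F$ require formulas of superpolynomial size. Under these assumptions:
\begin{itemize}
\item[$\circ$] Boolean formulas are not properly learnable in polynomial time. Neural networks with two hidden layers cannot be efficiently learned by networks of any constant depth and any polynomial size.
\item[$\circ$] Already for $\F$-polynomials of degree $d$ with $N$ variables and $N$ monomials, weak learning with such hypotheses takes time $N^{\Omega(d)}$. Gaussian elimination matches this bound.
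\end{itemize}
The proof applies to any class of hypotheses that is too weak to do linear algebra. Its main ingredient is a form of witness encryption whose decryption function is a sparse polynomial and whose security reduces to the worst-case hardness of the determinant.
\end{abstract}

\section{Introduction}

Valiant~\cite{Val84} observed that cryptography limits what can be learned efficiently, and asked whether such limits also follow from the hardness of $\NP$. The cryptographic route has been very successful. Kearns and Valiant~\cite{KV94} used it to show that formulas and constant-depth threshold circuits are hard to learn, and later work reached much simpler classes~\cite{KS09,DV21,Var26}. Some of these results start from worst-case lattice problems, but those assumptions also yield cryptography. Much less is known from assumptions about the worst-case complexity of SAT.

\paragraph{The barrier, and recent progress.}
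Applebaum, Barak, and Xiao~\cite{ABX08} showed that standard reductions cannot prove improper learning $\NP$-hard unless the polynomial hierarchy collapses. Blanc, Koch, Strassle, and Tan~\cite{BKST25} recently got around this barrier by limiting the number of samples. Their reduction guesses the labels of the training set, and it rules out sample-efficient learners for a concept class built from an $\NP$ verifier. That class becomes easy to learn once the number of samples reaches the circuit size of a concept. They ask whether worst-case assumptions can also explain the hardness of previously studied classes.

Hirahara~\cite{Hir22} limits the size of the hypothesis instead. He shows that it is $\NP$-hard to learn programs of size $s$ on $n$-bit inputs by programs of size $s\cdot n^{o(1)}$. Neither result rules out a learner that simply uses polynomially more samples and a polynomially larger model.

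\paragraph{Learners with arbitrary polynomial resources.}
Against such learners, hardness from SAT is known only for weak hypothesis classes. Examples are DNFs and unions of halfspaces~\cite{ABFKP08}, and, in recent work of Cavalar, de Rezende, Gray, and Santhanam~\cite{CRGS26}, monotone circuits. These are classes for which we can prove superpolynomial circuit lower bounds. The $\NP$-hardness of training a neural network~\cite{BR88} concerns a fixed architecture and does not apply to overparameterized networks.

This leaves a basic case of the program of Pitt and Valiant~\cite{PV88} open. Can one show, without cryptographic or average-case assumptions, that formulas cannot be learned by formulas, or neural networks by larger neural networks?

\section{This Work}

We show that one can. We use the randomized exponential time hypothesis (ETH), as do~\cite{BKST25,CRGS26}, together with one circuit lower bound.

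\begin{hypothesis}[Linear algebra has no small formulas]\label{hyp:formula}
For every $c$ and all sufficiently large $\lambda$, no formula of size $\lambda^c$ computes the parity of the number of paths from vertex $1$ to vertex $\lambda$ in a given acyclic graph on $\lambda$ vertices.
\end{hypothesis}

This problem is complete for $\PL$, as is the determinant over $\F$~\cite{Dam90}. Hypothesis~\ref{hyp:formula} is thus the nonuniform, almost-everywhere form of $\PL\not\subseteq\NC$. It is a worst-case statement about a problem in $\mathsf P$, and it is implied by the corresponding separation of logspace from $\NC$. It is not known to imply one-way functions, even together with ETH.

\subsection{Sparse polynomials are hard to learn}

Let $\mcP_d$ be the class of $\F$-polynomials of degree at most $d$ that have $N$ variables and at most $N$ monomials. It is learnable from $O(dN\log N)$ examples if time is not a concern~\cite{BEHW89}. Our main result is the lower bound in the following theorem.

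\begin{tcolorbox}[colback=white,arc=1mm,boxrule=0.25mm]
\begin{theorem}[Informal; see Theorem~\ref{thm:formal}]\label{thm:intro}
Assume randomized ETH and Hypothesis~\ref{hyp:formula}. Any algorithm that learns $\mcP_d$ and outputs a formula, a constant-depth threshold circuit, or a constant-depth ReLU network requires time $N^{\Omega(d)}$. This holds with no further restriction on the number of samples or the size of the hypothesis, and even for accuracy $\frac12+N^{-\varepsilon d}$, where $\varepsilon>0$ is a small constant.
\end{theorem}
\end{tcolorbox}

Gaussian elimination over all monomials learns $\mcP_d$ in time $N^{O(d)}$ and outputs a polynomial, so the exponent is tight up to a constant factor.

\paragraph{Other assumptions.}
The randomized strong exponential time hypothesis (SETH) improves the bound to $N^{d-4}$ for formula and threshold circuit hypotheses. For a superpolynomial bound, ETH can be weakened to the assumption that $k$-Clique cannot be solved with an exponent independent of $k$. Hypothesis~\ref{hyp:formula} is needed only for the model in which hypotheses are written. For example, for neural networks it suffices that path parity has no polynomial-size threshold circuits of constant depth.

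\subsection{Corollaries for formulas and neural networks}

\begin{corollary}\label{cor:proper}
Assume randomized ETH and Hypothesis~\ref{hyp:formula}, and let $D$ be any constant. No polynomial-time algorithm learns
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item formulas by formulas,
\item depth-$3$ threshold circuits by depth-$D$ threshold circuits, or
\item ReLU networks with two hidden layers by ReLU networks with $D$ hidden layers.
\end{enumerate}
If Hypothesis~\ref{hyp:formula} holds for branching programs in place of formulas, then branching programs are not properly learnable in polynomial time either.
\end{corollary}

The same construction shows that the smallest formula fitting a data set cannot be approximated within any polynomial. Cavalar et al.~\cite{CRGS26} prove a statement of this kind for monotone circuits.

\begin{corollary}\label{cor:gap}
Assume randomized ETH and Hypothesis~\ref{hyp:formula}. For every $c\ge1$, no randomized polynomial-time algorithm, given a list of labeled examples in $\{0,1\}^N$, distinguishes between these two cases:
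\begin{itemize}[itemsep=0pt]
\item[$\circ$] some $\F$-polynomial with at most $N$ monomials fits every example;
\item[$\circ$] every formula of size $N^c$ fits at most a $\frac12+N^{-c}$ fraction of the examples.
\end{itemize}
\end{corollary}

Table~\ref{tab} compares these results with earlier ones. To our knowledge they are the first worst-case, non-cryptographic lower bounds against learners that output general formulas or constant-depth networks of arbitrary polynomial size.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
 & Assumption & Samples & Hypotheses ruled out\\ \hline\hline
\cite{KV94,DV21} & cryptographic & any polynomial & all\\ \hline
\cite{BKST25} & $\RP\ne\NP$, or ETH & below concept size & all\\ \hline
\cite{Hir22} & $\NP\not\subseteq\mathsf{BPP}$ & any polynomial & size $s\cdot n^{o(1)}$\\ \hline
\cite{ABFKP08} & $\RP\ne\NP$ & any polynomial & DNFs, unions of halfspaces\\ \hline
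\cite{CRGS26} & ETH & any polynomial & monotone circuits\\ \hline
\textbf{This work} & ETH and $\PL\not\subseteq\NC$ & any polynomial & formulas, constant-depth networks\\ \hline
\end{tabular}
\caption{Lower bounds for polynomial-time learners. ETH means randomized ETH.}
\label{tab}
\end{table}

\section{Technical Overview}

\subsection{A learning problem based on covering}

Split the variables of a CNF into $K$ groups, each with $n$ assignments. The assignments falsifying a clause form a box $S_1\times\dots\times S_K\subseteq[n]^K$, and the CNF is satisfiable exactly when its boxes leave some point $a$ uncovered.

A labeled example will be an encryption of a random bit $b$, labeled by $b$. It consists of matrices $U_1,\dots,U_K$, each with $n$ rows, and a tensor $Z$ of order $K$. A point $a$ decrypts it by contracting $Z$ with row $a_i$ of $U_i$ for every $i$. The tensor is block diagonal. One $1\times\dots\times1$ block holds $b$, and each box has a random block that contributes only when $a$ lies in that box. An uncovered point therefore recovers $b$, and it does so by evaluating a sparse polynomial. Finally, we hide the blocks by a random change of basis in each of the $K$ directions.

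\subsection{A good hypothesis computes determinants}

Suppose now that the boxes cover $[n]^K$. We show that a hypothesis predicting $b$ must be able to tell a random linear combination of the rows of a random matrix from a random vector. That task is as hard as the determinant in the worst case.

A hypothesis that fails at this task does not notice two changes to the list of boxes: adding a box contained in an existing one, and merging two boxes that differ in one direction. With these moves and $K+1$ spare blocks, we can walk through $[n]^K$ and build the box $[n]^K$ itself. Once that box is present, $b$ can be erased. The walk has about $n^K$ steps, but it occurs only in the analysis. Each example has length close to $n$, whatever $K$ is. A learner with a fixed polynomial running time would therefore solve SAT in time $2^{\delta v}$ on $v$ variables for every $\delta>0$.

\paragraph{Sources of the ideas.}
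Our examples form a witness encryption scheme~\cite{GGSW13}, with relaxed efficiency in the spirit of~\cite{BJKPW18}. Witness encryption was used to prove hardness of circuit minimization by Huang, Ilango, and Ren~\cite{HIR23}. The walk through all inputs with a few spare blocks follows the ``tribes'' hybrid argument of Gentry, Lewko, and Waters~\cite{GLW14}, which assumes cryptographic multilinear maps. Cryptography against $\NC$ from $\PL\not\subseteq\NC$ is due to Degwekar, Vaikuntanathan, and Vasudevan~\cite{DVV16}. It builds on~\cite{IK00} and was developed further in~\cite{WPC21}. Random changes of basis go back to Kilian~\cite{Kil88}. What is new here is the tensor construction, and the proof that its whole hybrid argument reduces to worst-case linear algebra through affine maps.

\subsection{Why the~\cite{ABX08} barrier does not apply}

The barrier concerns reductions that remain sound whatever accurate hypothesis the learner returns. Ours does not. Whether or not the CNF is satisfiable, the label of an example can be read off from the rank of a single matrix (Claim~\ref{clm:rank}). Satisfiability decides only whether there is also a \emph{shallow} way to compute the label, and our algorithm inspects the hypothesis to check that it has the promised form.

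\section{Discussion and Future Work}

Our results do not settle Valiant's question in full. The learner is an arbitrary efficient algorithm, but its hypothesis must come from a class that cannot compute determinants. This restriction is inherent to our distributions. By Claim~\ref{clm:rank} and~\cite{Mul87}, they are predicted by circuits of polynomial size and depth $O(\log^2N)$. In the satisfiable case they thus separate two tasks: a predictor of depth $O(\log^2 N)$ needs no training, while finding one of depth $O(\log N)$ is intractable, although a depth-two predictor exists.

We also use ETH and not just $\RP\neq\NP$, because the hybrid argument visits every assignment. It would be interesting to remove this loss, and to replace sparse polynomials by DNFs. Membership queries cannot be added to Theorem~\ref{thm:intro}, since they make sparse polynomials efficiently learnable~\cite{SS96}.

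\section{Preliminaries}

\paragraph{Notation.}
Vectors and matrices are over $\F$, and $e_p$ is a standard basis vector. For a matrix $M$, we write $M[S,J]$ for the submatrix with rows $S$ and columns $J$. The parameters $K$ and $d$ are constants, on which $O(\cdot)$ may depend. Running times are for random access machines.

\subsection{Learning theory}

A \emph{hypothesis class} $\mcH$ is a set of strings that describe Boolean functions. We require a nondecreasing polynomial bound $E(s)$ on the time needed to check that a string of length $s$ belongs to $\mcH$ and to evaluate it on an input. For formulas, branching programs, and threshold circuits of a fixed depth, $E(s)=\tilde O(s)$. Threshold circuits and ReLU networks have integer weights written in binary, and a ReLU network ends in a threshold unit.

\begin{definition}[PAC learning]
An algorithm \emph{learns $\mathcal C$ by $\mcH$ with advantage $\gamma$} if the following holds for every $f\in\mathcal C$ and every distribution $\D$. Given independent examples $(x,f(x))$ with $x\sim\D$, with probability at least $2/3$ it outputs $h\in\mcH$ such that $\Pr_{x\sim\D}[h(x)=f(x)]\ge\frac12+\gamma$.
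\end{definition}

A learner running in time $T$ draws at most $T$ examples and outputs a string of length at most $T$.

\subsection{Complexity theory}

\subsubsection{The covering problem}

All algorithms in the following assumptions are randomized with bounded error.
\begin{itemize}[itemsep=0pt]
\item[$\circ$] \emph{Randomized ETH:} for some $\delta>0$, 3-SAT on $v$ variables cannot be solved in time $O(2^{\delta v})$.
\item[$\circ$] \emph{Randomized SETH:} for every $\varepsilon>0$ there is a $k$ such that $k$-SAT cannot be solved in time $O(2^{(1-\varepsilon)v})$.
\item[$\circ$] \emph{Clique hypothesis:} for every $c$ there is a $k$ such that $k$-Clique on $\nu$ vertices cannot be solved in time $O(\nu^c)$.
\end{itemize}

A \emph{box} is a tuple $\beta=(S_1,\dots,S_K)$ of subsets of $[n]$, called its \emph{sides}. It covers the points of $S_1\times\dots\times S_K$. Containment and union of boxes are taken side by side. The box with all sides empty is written $\varnothing$. Throughout the paper,
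\[\lambda=\lceil n^{1/(4K)}\rceil .\]

\begin{definition}
In the problem $\Cover_K$, we are given $r\le\lambda-K-1$ boxes and must decide whether they leave a point of $[n]^K$ uncovered.
\end{definition}

This is the $K$-Orthogonal Vectors problem in dimension $r$. Its hardness is standard (see~\cite{Wil05}), and we include the proof.

\begin{fact}\label{fact:cover}
The following hold for randomized algorithms for $\Cover_K$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Under randomized ETH, there is a $\delta>0$ such that for all large $K$ none runs in time $O(n^{\delta K})$.
\item Under the Clique hypothesis, for every $c$ there is a $K\ge3$ for which none runs in time $O(n^c)$.
\item Under randomized SETH, for every $K\ge2$ none runs in time $O(n^{K-1/2})$.
\end{enumerate}
\end{fact}

\begin{proof}
Split the $v$ variables of a $k$-CNF into $K$ groups of size $\lceil v/K\rceil$, adding dummy variables if necessary, and let $n=2^{\lceil v/K\rceil}$. Each clause gives the box of assignments that falsify it. There are at most $(2v+1)^k=\mathrm{polylog}(n)$ distinct clauses, and the boxes can be written down in time $\tilde O(n)$. This proves (i) and (iii).

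For (ii), we may take $k\ge3$. Let $K=\binom k2$ and $n=\nu^2$. The coordinate indexed by a pair $i<j$ holds a proposal for the $i$th and $j$th vertices of the clique. For each coordinate, one box covers the points whose proposal in that coordinate is not an edge. Now take two coordinates sharing an index $i$, a bit position, and a bit value. One box covers the points where the first proposal for vertex $i$ has that value in that position and the second does not. There are $O(\log n)$ boxes in all, and the uncovered points are exactly the ordered $k$-cliques.
\end{proof}

\subsubsection{Shallow hypothesis classes}

For a strictly upper triangular matrix $G\in\F^{\lambda\times\lambda}$, viewed as an acyclic graph, the parity of the number of paths from $1$ to $\lambda$ is
\[\Path_\lambda(G)=e_1\T(\Id+G+G^2+\cdots)e_\lambda=e_1\T(\Id+G)^{-1}e_\lambda .\]

\begin{definition}[Shallow classes]\label{def:shallow}
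A function of $G$ is a \emph{$t$-fold vote of $h$} if it equals
\[\mathbf 1\big[h(\Lambda_1(G))+\dots+h(\Lambda_t(G))\ge\theta\big]\]
or its negation, for some affine maps $\Lambda_1,\dots,\Lambda_t$ over $\F$ and some $\theta$. The sum is over the integers. A class $\mcH$ is \emph{shallow} if for every $c$ and all large $\lambda$, the function $\Path_\lambda$ is not a $t$-fold vote of any $h\in\mcH$ with $t\le \lambda^c$ and with description length and input length at most $\lambda^c$.
\end{definition}

\begin{fact}\label{fact:shallow}
Under Hypothesis~\ref{hyp:formula}, the classes of formulas, of depth-$D$ threshold circuits, and of depth-$D$ ReLU networks are shallow, for every constant $D$. For the latter two it suffices to assume Hypothesis~\ref{hyp:formula} for constant-depth threshold circuits. If Hypothesis~\ref{hyp:formula} holds for branching programs, then branching programs are shallow.
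\end{fact}

\begin{proof}
Parity and majority have polynomial-size formulas, branching programs, and constant-depth threshold circuits. In each of these models, a constant number of layers of composition increases size polynomially. So a polynomial-size vote of $h$ has polynomial size in the same model as $h$. Iterated addition, multiplication, and comparison of binary integers have constant-depth majority circuits of polynomial size~\cite{CSV84}. Hence so do depth-$D$ threshold circuits and ReLU networks, and such majority circuits have polynomial-size formulas.
\end{proof}

\section{The hard distribution and its basic properties}

\subsection{A distribution for every list of boxes}

Fix $K\ge3$. Let $I$ be the disjoint union of a singleton $B_0=\{0\}$ and \emph{blocks} $B_1,\dots,B_\lambda$, each of size $\lambda$. Put $w=|I|=\lambda^2+1$. The \emph{type} of $z\in I^K$ is the tuple $(c_1,\dots,c_K)$ with $z_i\in B_{c_i}$.

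\paragraph{Examples and concepts.}
An example is a tuple $x=(U_1,\dots,U_K,Z)$ with $U_i\in\F^{[n]\times I}$ and $Z\in\F^{I^K}$. Its length is
\[N=Knw+w^K=O(n^{1+1/(2K)}).\]
For $a\in[n]^K$, define
\[f_a(x)=\sum_{z\in I^K}Z[z]\prod_{i=1}^KU_i[a_i,z_i].\]
This polynomial has degree $K+1$ and $w^K\le N$ monomials, so $f_a\in\mcP_{K+1}$.

\paragraph{Scrambling.}
Let $Z^{(i)}$ be $Z$ written as a matrix, with rows indexed by $z_i$ and columns by the other $K-1$ indices. A \emph{change of basis in direction $i$} by an invertible $R\in\F^{I\times I}$ is the map
\[(U_i,\,Z^{(i)})\mapsto(U_iR,\,R^{-1}Z^{(i)}).\]
It preserves $U_iZ^{(i)}$, and hence every $f_a(x)$. Changes of basis in different directions commute. To \emph{scramble} $x$ is to apply an independent, uniformly random change of basis in each direction. Two examples related by a change of basis have the same distribution after scrambling. For fixed choices of the matrices $R$, scrambling is a linear map on $\F^N$.

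\begin{definition}[Templates and configurations]
A \emph{template} declares each of the $N$ entries of an example to be a constant or to be \emph{free}. Its \emph{distribution} is obtained by filling the free entries with independent uniform bits and then scrambling.

A \emph{configuration} consists of a list of $\lambda$ boxes $\beta_c=(S_{1,c},\dots,S_{K,c})$, a \emph{pattern} $\Pi\subseteq\{0,\dots,\lambda\}^K$, and a bit $b$. We say that $\beta_c$ occupies \emph{slot} $c$. The configuration defines the following template.
\begin{itemize}[itemsep=0pt]
\item[$\circ$] $U_i[a,0]=1$ for all $i$ and $a$.
\item[$\circ$] For $p\in B_c$ with $c\ge1$, the entry $U_i[a,p]$ is free if $a\in S_{i,c}$ and is $0$ otherwise.
\item[$\circ$] $Z[z]$ is free if the type of $z$ is in $\Pi$. Otherwise it is $b$ if $z=(0,\dots,0)$, and $0$ if not.
\end{itemize}
\end{definition}

Let $\Delta=\{(c,\dots,c):c\in[\lambda]\}$. For a list $L$ of $\lambda$ boxes, let $\D_b(L)$ be the distribution of the configuration $(L,\Delta,b)$.

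\begin{definition}[The hard distribution]
Given an instance $\beta_1,\dots,\beta_r$ of $\Cover_K$, let $L_0$ be this list padded with $\lambda-r\ge K+1$ copies of $\varnothing$. The distribution $\D$ draws a uniform bit $b$ and $x\sim\D_b(L_0)$, and outputs $(x,b)$.
\end{definition}

A sample from $\D$ can be drawn in expected time $O(Nw)\le O(N^2)$, using rejection sampling for the invertible matrices.

\subsection{Formal statement of Theorem~\ref{thm:intro}}

\begin{theorem}\label{thm:formal}
Let $\mcH$ be a shallow hypothesis class.
\begin{enumerate}[label=(\roman*)]
\item Under randomized ETH, there is an $\varepsilon>0$ such that for all large $d$, no algorithm learns $\mcP_d$ by $\mcH$ with advantage $N^{-\varepsilon d}$ in time $O(N^{\varepsilon d})$.
\item Under the Clique hypothesis, for every $c$ there is a $d$ such that no algorithm learns $\mcP_d$ by $\mcH$ with advantage $N^{-c}$ in time $O(N^c)$.
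\item Under randomized SETH, if $E(s)=\tilde O(s)$, then for every $d\ge5$ no algorithm learns $\mcP_d$ by $\mcH$ with constant advantage in time $O(N^{d-4})$.
\end{enumerate}
\end{theorem}

\subsection{Basic properties of the distribution}

\begin{claim}[An uncovered point gives a consistent concept]\label{clm:complete}
If no $\beta_c$ covers $a$, then $f_a(x)=b$ for every $(x,b)$ in the support of $\D$.
\end{claim}

\begin{proof}
We may evaluate $f_a$ before scrambling. The term $z=(0,\dots,0)$ equals $b$. Every other term with $Z[z]\ne0$ has type $(c,\dots,c)$ for some $c\ge1$. There is an $i$ with $a_i\notin S_{i,c}$, so $U_i[a_i,z_i]=0$ and the term vanishes.
\end{proof}

The next claim is not needed for the lower bound. It shows why the lower bound must restrict the hypothesis.

\begin{claim}[Rank predicts the label]\label{clm:rank}
For every instance, with probability at least $1-\lambda2^{\lambda-\lambda^2}$ over $(x,b)\sim\D$, we have $b=1$ if and only if $Z^{(1)}$ has rank $w$.
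\end{claim}

\begin{proof}
Scrambling multiplies $Z^{(1)}$ by invertible matrices on both sides, so it preserves the rank. Before scrambling, and after deleting zero columns, $Z^{(1)}$ is block diagonal. Its blocks are the entry $b$ and $\lambda$ uniform matrices of size $\lambda\times\lambda^{K-1}$. Each of the latter has dependent rows with probability at most $2^{\lambda-\lambda^{K-1}}$.
\end{proof}

\section{Main reduction}

This section proves the following lemma, which uses no complexity assumption.

\begin{lemma}[Good hypotheses do linear algebra]\label{lem:main}
Suppose that $\beta_1,\dots,\beta_r$ cover $[n]^K$. Let $h:\F^N\to\{0,1\}$ be any function with $\Pr_{(x,b)\sim\D}[h(x)=b]\ge\frac12+\gamma$, where $\gamma>0$. Then $\Path_\lambda$ is a $t$-fold vote of $h$ for some $t=O(\lambda^4n^{2K}/\gamma^2)$.
\end{lemma}

We will connect $\D_0(L_0)$ to $\D_1(L_0)$ by steps of the following kind.

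\begin{definition}[Adjacent distributions]
Two distributions on a vector space over $\F$ are \emph{adjacent} if they can be named $\mathcal Q_0$ and $\mathcal Q_1$ so that the following holds. There is a random affine map $\Lambda$ such that, for every $G$, the distribution of $\Lambda(G)$ is exactly $\mathcal Q_{\Path_\lambda(G)}$.
\end{definition}

Adjacency is symmetric. It is preserved when the same random affine map is applied to both distributions.

\subsection{One step}

We start with the usual random self-reduction for linear dependence (compare~\cite{IK00,DVV16}).

\begin{claim}\label{clm:rsr}
Let $M\ge0$, and let $A\in\F^{\lambda\times M}$, $\alpha\in\F^\lambda$, and $u\in\F^{1\times M}$ be uniform and independent. The distributions of $(A,\alpha\T A)$ and $(A,u)$ are adjacent.
\end{claim}

\begin{proof}
Let $X=[\,\Id+G\mid e_\lambda\,]$, a $\lambda\times(\lambda+1)$ matrix, and let $\xi=(e_1\T,0)$. The matrix $X$ has rank $\lambda$, and its kernel is spanned by $((\Id+G)^{-1}e_\lambda,\,1)$. The inner product of $\xi$ with this vector is $\Path_\lambda(G)$. So $\xi$ lies in the row space of $X$ if and only if $\Path_\lambda(G)=0$.

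Choose $Y\in\F^{(\lambda+1)\times M}$ and $\rho\in\F^\lambda$ uniformly, and set
\[\Lambda(G)=\big(XY,\ (\xi+\rho\T X)Y\big).\]
For fixed $Y$ and $\rho$, this is affine in $G$. If $\Path_\lambda(G)=1$, then the rows of $X$ together with $\xi+\rho\T X$ are linearly independent, so $\Lambda(G)$ is uniform. Otherwise $\xi=\sigma\T X$ for some $\sigma$. Then $\Lambda(G)=(A,\alpha\T A)$, where $A=XY$ and $\alpha=\sigma+\rho$ are uniform and independent.
\end{proof}

The next claim is the heart of the proof. It says that a random block can pass its randomness on to another coordinate.

\begin{claim}\label{clm:step}
Fix a template and a direction $i$, and write $P=U_i$ and $Q=Z^{(i)}$. Let $B=B_c$ for some $c\ge1$. Suppose there are a set $S$ of rows of $P$ and a set $J$ of columns of $Q$ such that
\begin{itemize}[itemsep=0pt]
\item[$\circ$] $P[S,B]$ is free, and the other entries of $P$ in the columns $B$ are $0$;
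\item[$\circ$] $Q[B,J]$ is free, and the other entries of $Q$ in the rows $B$ are $0$.
\end{itemize}
Let $p\in I\setminus B$. Each of the following changes gives a template whose distribution is adjacent to the original one.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If column $p$ of $P$ is $0$ outside $S$, make $Q[p,J]$ free.
\item If row $p$ of $Q$ is $0$ outside $J$, make $P[S,p]$ free.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Consider the following random map on pairs $(A,y)$ with $A\in\F^{B\times J}$ and $y\in\F^{1\times J}$. Fill in the original template, using $A$ for $Q[B,J]$ and fresh uniform bits for the other free entries. Call the resulting matrices $(P,Q)$. Then add $y$ to $Q[p,J]$, and scramble. For fixed random choices, this map is affine in $(A,y)$. By Claim~\ref{clm:rsr}, it suffices to identify its output in two cases.

If $(A,y)$ is uniform, the output has the distribution of the new template.

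Suppose instead that $y=\alpha\T A$. Extend $\alpha$ by zeros to a vector in $\F^I$, and let $R=\Id+e_p\alpha\T$. Since $p\notin B$, we have $R^2=\Id$. The rows $B$ of $Q$ vanish outside $J$, so adding $y$ turns $(P,Q)$ into $(P,RQ)$. This is related by a change of basis to
\[(PR,\,Q)=\big(P+(Pe_p)\alpha\T,\ Q\big).\]
The column $Pe_p$ vanishes outside $S$, so the added matrix is supported on $S\times B$. It is determined by $\alpha$ and column $p$, while $P[S,B]$ is uniform and independent of $\alpha$ and of all other entries. Thus the example with $(PR,Q)$ has the same distribution as the example with $(P,Q)$. After scrambling, we get the distribution of the original template.

(b) Now take $A\in\F^{B\times S}$. Use $A\T$ for $P[S,B]$, add $y\T$ to $P[S,p]$, and scramble. A uniform $(A,y)$ again gives the new template. If $y=\alpha\T A$, the modified pair is $(PR,Q)$ with $R=\Id+\alpha e_p\T$. This is related by a change of basis to $(P,RQ)$. The matrix $RQ-Q=\alpha(e_p\T Q)$ is supported on $B\times J$, and the uniform submatrix $Q[B,J]$ absorbs it as before.
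\end{proof}

We now restate this in terms of configurations. The \emph{slice} $\Pi_{i,c}$ is the set of tuples in $\Pi$ whose $i$th coordinate is $c$, with that coordinate deleted. By convention, $S_{i,0}=[n]$. For a direction $i$ and a slot $c\in[\lambda]$, we have two rules.

\begin{description}[itemsep=0pt]
\item[Rule 1.] If $c'\in\{0,\dots,\lambda\}\setminus\{c\}$ and $S_{i,c'}\subseteq S_{i,c}$, enlarge $\Pi$ by replacing $\Pi_{i,c'}$ with $\Pi_{i,c'}\cup\Pi_{i,c}$.
\item[Rule 2.] If $c'\in[\lambda]\setminus\{c\}$ and $\Pi_{i,c'}\subseteq\Pi_{i,c}$, replace $S_{i,c'}$ with $S_{i,c'}\cup S_{i,c}$.
\end{description}

We say that the rule is applied \emph{from $c$ to $c'$} in direction $i$.

\begin{claim}\label{clm:rule}
The distributions before and after one application of a rule are joined by a chain of at most $\lambda$ adjacent steps.
\end{claim}

\begin{proof}
The block $B_c$ satisfies the conditions of Claim~\ref{clm:step}, with $S=S_{i,c}$ and with $J$ the set of columns whose type lies in $\Pi_{i,c}$. Apply part (a) for Rule~1, or part (b) for Rule~2, to each $p\in B_{c'}$ in turn. These steps do not alter the columns $B_c$ of $P$ or the rows $B_c$ of $Q$, so the conditions continue to hold.
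\end{proof}

\subsection{Adding and merging boxes}

\begin{claim}[Fusing two slots]\label{clm:fuse}
Consider a configuration $(L,\Delta,b)$ with boxes $\beta$ and $\beta'$ in distinct slots $c$ and $c'$. Suppose that either
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\beta'\subseteq\beta$, or
\item $\beta$ and $\beta'$ have the same sides in all directions except possibly one direction $j$.
\end{enumerate}
Then $2K$ applications of the rules lead to the configuration in which both slots hold $\beta\cup\beta'$, the pattern is $\Delta\cup\{c,c'\}^K$, and everything else is unchanged.
\end{claim}

\begin{proof}
(a) Apply Rule~1 from $c$ to $c'$ in directions $1,\dots,K$. After direction $i$, the pattern is
\[\Delta\cup\big(\{c,c'\}^i\times\{c\}^{K-i}\big).\]
At the end, the slices of $c$ and $c'$ are equal in every direction. Now apply Rule~2 from $c$ to $c'$ in every direction.

(b) In each direction $i\ne j$, apply Rule~1 from $c$ to $c'$ and then from $c'$ to $c$. Starting from $(c,\dots,c)$, this generates every tuple in $\{c,c'\}^K$ with $j$th coordinate $c$. Starting from $(c',\dots,c')$, it generates the others. The slices of $c$ and $c'$ are now equal, so we may apply Rule~2 both ways in direction $j$.
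\end{proof}

This justifies two \emph{moves} on a list of boxes. Each changes two slots only.

\begin{description}[itemsep=0pt]
\item[Add.] If $\beta'\subseteq\beta$, replace $(\beta,\varnothing)$ with $(\beta,\beta')$.
\item[Merge.] If $\beta$ and $\beta'$ differ in at most one direction, replace $(\beta,\beta')$ with $(\beta\cup\beta',\varnothing)$.
\end{description}

\begin{claim}\label{clm:move}
If $L'$ is obtained from $L$ by one move, then $\D_b(L)$ and $\D_b(L')$ are joined by a chain of at most $4K\lambda$ adjacent steps.
\end{claim}

\begin{proof}
By Claim~\ref{clm:fuse}, both $(L,\Delta,b)$ and $(L',\Delta,b)$ lead to the same fused configuration. For Add, use case (a) on both lists. For Merge, use case (b) on $L$ and case (a) on $L'$. Now apply Claim~\ref{clm:rule} and the symmetry of adjacency.
\end{proof}

\begin{claim}[Deriving the full box]\label{clm:walk}
If $\beta_1,\dots,\beta_r$ cover $[n]^K$, then fewer than $2n^K$ moves transform $L_0$ into a list that contains the box $([n],\dots,[n])$.
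\end{claim}

\begin{proof}
For $u\in[n]^j$, let $[u]=(\{u_1\},\dots,\{u_j\},[n],\dots,[n])$. We prove the following by downward induction on $j$. Suppose a list has $\beta_1,\dots,\beta_r$ in its first $r$ slots and has $\varnothing$ in at least $K-j+1$ other slots. Then $2n^{K-j}-1$ moves put $[u]$ in one of those slots and leave the rest of the list as it was.

If $j=K$, the point $u$ is covered by some $\beta_c$. Then $[u]\subseteq\beta_c$, and one Add suffices.

If $j<K$, first derive $[u,1]$ in some slot $s$. At least $K-j$ spare slots remain. For $a=2,\dots,n$, use them to derive $[u,a]$, and then merge it into slot $s$. The merge is allowed because the two boxes differ only in direction $j+1$, and it empties the slot that held $[u,a]$. At the end, slot $s$ holds $[u]$. The number of moves is
\[n(2n^{K-j-1}-1)+(n-1)=2n^{K-j}-1.\]

The case $j=0$ is the claim, since $L_0$ has at least $K+1$ spare slots.
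\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

Let $L_1$ be the list given by Claim~\ref{clm:walk}, with the full box in slot $c$. Since $S_{i,c}=[n]$ for all $i$, we may apply Rule~1 from $c$ to $0$ in directions $1,\dots,K$, starting from $(L_1,\Delta,b)$. After direction $i$, the pattern contains $\{0,c\}^i\times\{c\}^{K-i}$. The final pattern therefore contains $(0,\dots,0)$. The entry $Z[0,\dots,0]$ is then free, and the template no longer depends on $b$.

So $\D_0(L_0)$ and $\D_1(L_0)$ are each joined to one common distribution. By Claims~\ref{clm:rule}, \ref{clm:move}, and~\ref{clm:walk}, they are joined to each other by a chain of at most
\[2\,(2n^K\cdot4K\lambda+K\lambda)\le18K\lambda n^K=:\ell\]
adjacent steps.

The assumption on $h$ says that its expectation under $\D_1(L_0)$ exceeds its expectation under $\D_0(L_0)$ by at least $2\gamma$. Hence the expectations of $h$ under some two adjacent distributions in the chain differ by at least $\eta=2\gamma/\ell$. This gives a random affine map $\Lambda$ and numbers $q_0,q_1$ with $|q_0-q_1|\ge\eta$ such that
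\[\mathbb E\,[h(\Lambda(G))]=q_{\Path_\lambda(G)}\qquad\text{for every }G.\]

Draw $t=\lceil2\lambda^2/\eta^2\rceil$ independent copies $\Lambda_1,\dots,\Lambda_t$. For a fixed $G$, Hoeffding's inequality shows that the average of the $h(\Lambda_j(G))$ deviates from its mean by $\eta/2$ or more with probability at most $2e^{-\lambda^2}$. There are at most $2^{\lambda^2/2}$ matrices $G$, and $\lambda\ge2$. So for some choice of the maps, no $G$ has such a deviation. Comparing the average with $(q_0+q_1)/2$ then computes $\Path_\lambda$ on every input. Finally, $t=O(\lambda^4n^{2K}/\gamma^2)$. \qed

\section{Proof of Theorem~\ref{thm:formal} and its corollaries}

We first apply Lemma~\ref{lem:main} to a shallow class.

\begin{claim}\label{clm:sound}
Let $\mcH$ be shallow, and fix $K\ge3$ and $c$. For all large $n$ and every instance whose boxes cover $[n]^K$, every $h\in\mcH$ of description length at most $N^c$ satisfies
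\[\Pr_{(x,b)\sim\D}[h(x)=b]<\tfrac12+N^{-c}.\]
\end{claim}

\begin{proof}
Otherwise, by Lemma~\ref{lem:main}, $\Path_\lambda$ is an $O(\lambda^4n^{2K}N^{2c})$-fold vote of $h$. Since $n\le\lambda^{4K}$, this number, the input length $N$, and the length of $h$ are bounded by a fixed polynomial in $\lambda$. This contradicts Definition~\ref{def:shallow} once $n$, and hence $\lambda$, is large enough.
\end{proof}

\begin{lemma}[Learners yield covering algorithms]\label{lem:alg}
Let $\mcH$ be shallow and $K\ge3$. Suppose an algorithm learns $\mcP_{K+1}$ by $\mcH$ with advantage $\gamma=\gamma(N)$ in time $T=T(N)$, where $T$ and $1/\gamma$ are polynomially bounded. Then $\Cover_K$ has a bounded-error randomized algorithm with running time
\[O\big(TN^2+(E(T)+N^2)/\gamma^2\big).\]
\end{lemma}

\begin{proof}
Given an instance, do the following.
\begin{enumerate}[itemsep=0pt]
\item Run the learner for at most $T$ steps on independent samples from $\D$.
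\item If it does not output a string $h\in\mcH$, answer ``covered''.
\item Estimate $\Pr_\D[h(x)=b]$ from $O(1/\gamma^2)$ fresh samples, so that the error is less than $\gamma/4$ with probability at least $0.99$.
\item Answer ``uncovered'' if and only if the estimate is at least $\frac12+\frac{3\gamma}4$.
\end{enumerate}

\paragraph{Runtime.} The expected running time is as stated. Stopping after a large constant multiple of it changes the acceptance probability by at most $0.01$.

\paragraph{Completeness.} Suppose some point $a$ is uncovered. By Claim~\ref{clm:complete}, the examples are labeled by $f_a\in\mcP_{K+1}$. The learner succeeds with probability at least $2/3$, so we answer ``uncovered'' with probability at least $0.65$.

\paragraph{Soundness.} Suppose the boxes cover $[n]^K$. The learner now has no guarantee, but any $h$ that passes Step~2 belongs to $\mcH$ and has length at most $T$. By Claim~\ref{clm:sound}, if $n$ is large then $h$ has accuracy less than $\frac12+\frac\gamma2$. So we answer ``uncovered'' with probability at most $0.02$.

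A constant number of repetitions gives bounded error. The finitely many small values of $n$ are handled by exhaustive search.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Put $K=d-1$, and fix $m\ge1$ with $E(s)=O(s^m)$. If $T$ and $1/\gamma$ are $O(N^c)$, then Lemma~\ref{lem:alg} solves $\Cover_K$ in time
\[O(N^{(m+2)c+2})\le O(n^{2(m+2)c+4}).\]
This exponent does not depend on $K$, so (ii) follows from Fact~\ref{fact:cover}(ii).

For (i), take $\delta$ from Fact~\ref{fact:cover}(i), and let $\varepsilon=\delta/(8(m+2))$ and $c=\varepsilon d\le2\varepsilon K$. The exponent is then at most $\delta K/2+4$, which is less than $\delta K$ for large $K$.

For (iii), we have $T=O(N^{K-3})$, so the running time is $\tilde O(N^{K-1})$. Since $N=O(n^{1+1/(2K)})$ and
\[(K-1)\left(1+\tfrac1{2K}\right)=K-\tfrac12-\tfrac1{2K},\]
this contradicts Fact~\ref{fact:cover}(iii).
\end{proof}

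Theorem~\ref{thm:intro} follows from part (i) and Fact~\ref{fact:shallow}.

\subsection{Corollaries of Theorem~\ref{thm:formal}}

\begin{proof}[Proof of Corollary~\ref{cor:proper}]
A concept in $\mcP_d$ is a parity of at most $N$ conjunctions. It therefore has a formula and a branching program of size $O(N^3)$. Parity has threshold circuits of depth two, so the concept also has a depth-$3$ threshold circuit of size $O(N^3)$. For ReLU networks, the first hidden layer computes the conjunctions. If $s$ is their integer sum, the second computes $\max(s-j,0)$ for $0\le j\le N$, and an integer combination of these values is $s\bmod2$.

In each case the exponent in the size bound does not depend on $d$. A polynomial-time learner for any of these classes would thus learn $\mcP_d$, for every $d$, in time $O(N^c)$ with $c$ independent of $d$. Its hypothesis class is shallow by Fact~\ref{fact:shallow}. This contradicts Theorem~\ref{thm:formal}(i) for large $d$.
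\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Given an instance of $\Cover_K$, draw $\lceil N^{3c+1}\rceil$ examples from $\D$. If some point is uncovered, Claim~\ref{clm:complete} puts us in the first case.

Suppose the boxes cover $[n]^K$ and $n$ is large. By Claim~\ref{clm:sound}, applied with $c+1$ in place of $c$, every formula of size $N^c$ has accuracy at most $\frac12+\frac12N^{-c}$ under $\D$. By Hoeffding's inequality, such a formula fits more than a $\frac12+N^{-c}$ fraction of the examples with probability at most $\exp(-N^{c+1}/2)$. There are $2^{O(N^c\log N)}$ such formulas, so with high probability we are in the second case.

A polynomial-time distinguisher would therefore solve $\Cover_K$ with an exponent independent of $K$, contradicting Fact~\ref{fact:cover}(i).
\end{proof}

\end{document}
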